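\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\pk}[1]{\left\langle #1\right\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Early or On Time? Predicting selfish traffic is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In Vickrey's queueing model of traffic, a stream of drivers travels from a source to a sink, and each driver picks a quickest route. The resulting dynamic equilibrium exists and has unique arrival times, but it has been open whether these times can be computed exactly. We show that they cannot: deciding whether the last driver arrives before a given deadline is equivalent to the halting problem. This holds on one fixed acyclic graph with fixed capacities, with only the transit times as input. Arrival times can be approximated in finite time, but computing them to a given number of bits is PSPACE-hard. Both hardness proofs treat a road network as a combination of spot markets and on-demand markets.
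\end{abstract}

\section{Introduction}

Rush-hour traffic changes by the minute. Queues form at bottlenecks, later drivers avoid them, and new queues form along the detours. The basic model of this process is due to Vickrey~\cite{V69}. Each road has a transit time and a capacity, and traffic in excess of the capacity waits in a queue. In a \emph{dynamic equilibrium}, also called a Nash flow over time, every driver reaches the destination as early as the other drivers allow.

Suppose a planner knows the network and the demand. Can she work out when the last driver will arrive? With one source, one sink and a constant inflow, there is reason to expect so. An equilibrium exists~\cite{CCL15}, its arrival times are unique~\cite{OSV21}, and each driver is delayed only by those who left earlier. Koch and Skutella~\cite{KS11} construct the equilibrium in order of departure, one linear \emph{phase} at a time. If the planner could choose the routes herself, she could find the best completion time in polynomial time~\cite{BDK93}.

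The question has nevertheless remained open. The phase-by-phase construction comes with no guarantee of termination (see~\cite{OSV21}), and it can take exponentially many steps~\cite{CCO22}. These are limits of one method. They leave room for an algorithm that finds a single arrival time without listing the phases.

We show that no algorithm does this exactly, and that no efficient algorithm does it to high precision unless $\mathrm{P}=\mathrm{PSPACE}$.

\subsection{Results and Techniques}

The \emph{makespan} is the time at which the last driver arrives. Our main result (Theorem~\ref{thm:main}) is that it is undecidable whether the equilibrium makespan is less than a given rational number. It is also undecidable whether a given road is used. We then complete the picture in two ways. The makespan can be approximated to any precision in finite time (Lemma~\ref{lem:computable}), so the first question is exactly as hard as the halting problem. Approximating it to $k$ bits is PSPACE-hard, even when the equilibrium has finitely many phases (Theorem~\ref{thm:pspace}).

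Our terminology comes from the analysis of cloud markets by Hoy, Immorlica and Lucier~\cite{HIL16}. There, a continuum of buyers chooses between an on-demand market, which has a fixed price and never runs out, and a spot market, whose price clears the supply. Their key idea is to describe an equilibrium by the cumulative volume sold on demand. This volume determines the spot prices, and it can be solved for recursively along the ordering of the buyers.

We build networks from two analogous ingredients. An on-demand arc never has a queue, so its delay is a fixed price. A spot arc always has a queue, so its delay adjusts until demand equals capacity. The cumulative on-demand volumes again determine all spot prices, and they obey a recursion along the ordering of the drivers. With many coupled markets, this recursion can be programmed: each volume can be made the running maximum of a prescribed affine function of the others, provided the feedback is weak.

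Weak feedback shrinks the stored data at every step. This does no harm, because a counter machine can be simulated by a map that commutes with scaling. The steps are timed by a small market with strong feedback, which ticks infinitely often in finite time.

The differences in makespan that our reductions create are very small. We do not settle the complexity of approximation within a constant factor, and we do not address the complexity of computing a single phase.

\subsection{Related Work}

Koch and Skutella~\cite{KS11} characterize the derivatives of an equilibrium as \emph{thin flows with resetting}. Cominetti, Correa and Larr\'e~\cite{CCL15} use them to prove existence, and Olver, Sering and Vargas Koch~\cite{OSV21} prove uniqueness and continuity. Kaiser~\cite{K22} computes a single phase efficiently on series-parallel graphs. The closest work to ours is that of Cominetti, Correa and Olver~\cite{CCO22}, who give networks with exponentially many phases. Other papers study the efficiency and monotonicity of the makespan~\cite{CCrO22,CDW26} and the improvement of steady-state travel times~\cite{DPRS26}. Hardness results are known for games with indivisible players~\cite{I17} and for centrally planned earliest arrival flows~\cite{DS19}. We know of no earlier hardness result, even NP-hardness, for evaluating the dynamic equilibrium of a given single-commodity network.

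Our tools have precedents outside traffic. The equations of our markets form a Skorokhod problem in an orthant, and the running-maximum form of such problems goes back to Harrison and Reiman~\cite{HR81}. Spiralling solutions in three dimensions are well known~\cite{BK91,BDH10}; our clock realizes one inside a traffic network. Undecidability is known for general systems with piecewise constant derivatives~\cite{AMP95}, and Gamarnik and Katz~\cite{GK15} use counter machines to prove it for the stability of Skorokhod problems. Those reductions may choose the dynamics freely, whereas a traffic network permits only special dynamics. Simulating machines by iterated piecewise linear maps is also classical~\cite{SS95}, and our registers imitate the sample-and-hold circuits of analog electronics.

\section{Preliminaries}

\textit{Network structure.}
A network is a directed graph with a source $s$ and a sink $t$. Parallel arcs are allowed. Each arc $e$ has a capacity $\nu_e>0$ and a transit time $\tau_e\ge0$. Every node is reachable from $s$ and can reach $t$, and no cycle has zero transit time. Flow that enters $e$ joins a first-in-first-out queue served at rate $\nu_e$, and then travels for time $\tau_e$.

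\textit{Demand structure.}
A mass $M$ of drivers enters the empty network at $s$, at a constant rate $u$. Driver $\phi\in[0,M]$ leaves at time $\phi/u$. An \emph{instance} is a network together with $u$ and $M$. All data are rational.

\textit{Solution concept: dynamic equilibrium.}
We use the standard description by labels~\cite{KS11,CCL15,OSV21}. The label $\ell_v(\phi)$ is the earliest time at which driver $\phi$ can reach $v$, and $x_e(\phi)$ is the mass of drivers in $[0,\phi]$ who use $e$. The \emph{gap} of an arc $e=vw$ is $q_e=\ell_w-\ell_v-\tau_e$. A positive gap is a queueing delay, and a negative gap means that the arc is on no quickest route.

An equilibrium is a family of nondecreasing Lipschitz functions $\ell_v,x_e$ on $[0,M]$, where $\ell_s(\phi)=\phi/u$, $x_e(0)=0$ and $\ell_v(0)$ is the transit distance from $s$ to $v$, such that:
\begin{enumerate}
\item[(E1)] $x(\phi)$ is an $s$--$t$ flow of value $\phi$, for every $\phi$;
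\item[(E2)] for every $\phi$, every node other than $s$ has an entering arc with $q_e\ge0$;
\item[(E3)] for every arc $e=vw$ and almost every $\phi$,
\[
x_e'=\nu_e\ell_w'\ \text{ if }q_e>0,\qquad
x_e'\le\nu_e\ell_w'\ \text{ if }q_e=0,\qquad
x_e'=0\ \text{ if }q_e<0 .
\]
\end{enumerate}
These are the normalized thin flow conditions, since $\ell_v'=\ell_w'$ almost everywhere on $\{q_e=0\}$. We use two published facts. Equilibria exist and can be extended to all $\phi\ge0$~\cite{KS11,CCL15}. All equilibria of an instance have the same labels~\cite{OSV21}. To determine the labels, it therefore suffices to exhibit one equilibrium on $[0,M]$.

\subsection{Market Formats}

A \emph{dual market} is an acyclic directed graph with two kinds of arcs.
\begin{description}
\item[Spot arcs] are given by a nonnegative matrix $N$ whose row and column sums are at most $1$. There is a spot arc $vw$ of weight $N_{vw}$ whenever $N_{vw}>0$.
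\item[On-demand arcs] each carry a \emph{margin} $c_e\ge0$.
\end{description}
The market also has a horizon $H\in(0,1]$ and a \emph{drift} $d_v$ at each node. We require $d_v=0$ if row $v$ of $N$ sums to $1$. Again all data are rational.

A \emph{run} consists of Lipschitz functions on $[0,H]$ that vanish at $0$: a \emph{price} $y_v$ for each node and a nondecreasing \emph{volume} $X_e$ for each on-demand arc. They must satisfy
\begin{align}
y_v(\theta)&=\sum_wN_{vw}y_w(\theta)+\sum_{e\text{ leaving }v}X_e(\theta)-\sum_{e\text{ entering }v}X_e(\theta)+d_v\theta, \label{eq:price}\\
\sigma_e&:=c_e+y_v-y_w\ge0\quad\text{and}\quad \sigma_eX_e'=0\text{ a.e.}\label{eq:slack}
\end{align}
for all nodes $v$ and on-demand arcs $e=vw$. We call $\sigma_e$ the \emph{slack}. By~\eqref{eq:price} and acyclicity, the volumes determine the prices. By~\eqref{eq:slack}, an on-demand arc sells only when its fixed price is competitive. Note that adding a spot arc \emph{into} a node does not change that node's equation.

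\subsection{Objectives}

We consider two questions about an instance. The first is whether the makespan $\ell_t(M)$ is less than a given deadline $T$. The second is whether a given arc $e$ is \emph{used}, meaning $x_e(M)>0$. In our instances the second answer, like the first, is the same in every equilibrium.

\section{Equilibrium Behavior of Dual Markets}

We first show that every run of a dual market occurs inside a traffic equilibrium, and that one price can be read off from the makespan. Call a node of a market \emph{exposed} if no arc enters it and no on-demand arc leaves it.

\begin{lemma}\label{lem:realize}
Given a dual market with $m$ nodes, an exposed node $r$ and a rational $K\ge1$, one can compute in polynomial time an acyclic instance, a deadline $T$, an arc $e^*$ and a rational $\eps>0$ with the following properties. The margins affect only the transit times. For every $K$-Lipschitz run in which $y_r$ is nonincreasing:
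\begin{enumerate}
\item[(a)] if $y_r(H)=0$, the makespan is $T$ and $e^*$ is unused;
\item[(b)] if $y_r(H)<0$, the makespan is at most $T-\eps|y_r(H)|/(3m)$ and $e^*$ is used.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the market nodes topologically, and put $\lambda_v=\frac12+\frac{i}{4m}$ if $v$ is the $i$th node. Let $\mathrm{row}_v$ and $\mathrm{col}_v$ be the row and column sums of $N$. Choose $\eps>0$ with $\eps K\le\frac1{16m}$ and $\eps|d_v|\le\min\{\frac1{16m},1-\mathrm{row}_v\}$ for all $v$. Define
\begin{align*}
g_v&=1-\mathrm{row}_v+\eps d_v,\\
a_v&=\sum_wN_{vw}\lambda_w+g_v-\lambda_v
=\sum_wN_{vw}(\lambda_w-\lambda_v)+(1-\mathrm{row}_v)(1-\lambda_v)+\eps d_v .
\end{align*}
Then $0\le g_v\le2$ and $0<a_v<1$. The last node has $g_v>0$.

The network has the market nodes, a helper $v^+$ for each of them, and $s$ and $t$. We index drivers by a parameter $\theta\in[-1,H]$, where $[-1,0]$ is a warm-up that builds the queues. Put $\ell_t=3(\theta+1)$ and
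\begin{align*}
&\ell_v=\ell_{v^+}=\lambda_v(\theta+1)&&\text{for }\theta\le0,\\
&\ell_v=\lambda_v+\theta+\eps y_v(\theta),\qquad \ell_{v^+}=\lambda_v+2\theta&&\text{for }\theta\ge0.
\end{align*}
All these labels have slope greater than $\frac12$. The label $\ell_s$, defined below, starts at $0$ and has slope less than $\frac12$. The following table lists the arcs, omitting any of capacity zero, and their flow rates with respect to $\theta$.
\[
\begin{array}{l|c|c|c|c}
\text{arc}&\text{capacity}&\text{transit time}&\text{rate, }\theta<0&\text{rate, }\theta>0\\ \hline
\text{spot }vw&N_{vw}&0&N_{vw}\ell_w'&N_{vw}\ell_w'\\
sv&1-\mathrm{col}_v&0&(1-\mathrm{col}_v)\ell_v'&(1-\mathrm{col}_v)\ell_v'\\
vt&g_v/3&0&g_v&g_v\\
sv^+&a_v/\lambda_v&0&a_v&2a_v/\lambda_v\\
v^+t&2a_v/(3\lambda_v)&3-\lambda_v&0&2a_v/\lambda_v\\
v^+v&2&0&a_v&0\\
\text{on-demand }e=vw&2&\lambda_w-\lambda_v+\eps c_e&0&\eps X_e'
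\end{array}
\]

We check (E3). Arcs in the first four rows have positive gap for $\theta>-1$, and their rate is their capacity times the slope at their head. For spot arcs, positivity holds because $|\eps y_v|\le\frac1{16m}$ and $\lambda_w-\lambda_v\ge\frac1{4m}$. The gap of $v^+t$ has the sign of $\theta$. The gap of $v^+v$ is zero during the warm-up and negative afterwards. The gap of an on-demand arc is negative for $\theta<0$ and equals $-\eps\sigma_e$ afterwards. The rates in the last three rows meet (E3) in each of these cases, using~\eqref{eq:slack} for the last row.

Every node other than $s$ is entered by an arc from the first four rows. This gives (E2), and it shows that all transit distances from $s$ are zero. Flow is conserved at $v^+$ by inspection. At $v$, the entering arcs from the first two rows have total capacity $1$ and so deliver $\ell_v'$. Conservation at $v$ is then the definition of $a_v$ for $\theta<0$, and the derivative of~\eqref{eq:price} for $\theta>0$.

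Now add an arc $e^*=rt$ with capacity $2$ and transit time $3-\lambda_r+2H$. Its gap is negative during the warm-up. Afterwards it equals $-2(H-\theta)-\eps y_r(\theta)$, which is increasing. Let $Z(\theta)$ be the positive part of this gap. Add $Z$ to $\ell_r$, and send additional flow at rate $Z'$ along $sr$ and $e^*$. The arc $sr$ has capacity $1$, so it still satisfies (E3). The new gap of $e^*$ is nonpositive, it vanishes wherever $Z>0$, and $Z'\le\ell_r'$. Since $0\le Z\le\eps|y_r|$, the new label $\ell_r$ lies between the old one and $\lambda_r+\theta$. Hence all other gaps keep their signs. No other rate changes, because $r$ is exposed.

Let $\Phi(\theta)$ be the cumulative flow into $t$. Then $\Phi=\Phi_0+Z$, where $\Phi_0$ depends on neither the run nor the margins. Since $Z'\le3$, we have $0<\sum_vg_v\le\Phi'\le9m$. Set
\[
u=20m,\qquad \ell_s=\Phi/u,\qquad M=\Phi_0(H),\qquad T=3(H+1).
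\]
Then $\ell_s'<\frac12$, as promised. The change of variable $\phi=\Phi(\theta)$ is Lipschitz in both directions. It preserves (E2) and (E3) and gives (E1), so its restriction to $\phi\le M$ is an equilibrium.

In case (a), $Z$ vanishes, the makespan is $T$, and the gap of $e^*$ is negative for all $\phi<M$. In case (b), $Z(H)=\eps|y_r(H)|$. Thus $\Phi(\theta_M)=M$ at some $\theta_M\le H-Z(H)/(9m)$, which gives the bound on the makespan. The arc $e^*$ carries $Z(\theta_M)=\Phi_0(H)-\Phi_0(\theta_M)>0$. For $\theta>0$ every other arc at $r$ has nonzero gap, so the labels determine this amount in every equilibrium.\qed
\end{proof}

\subsection{An Example: A Clock}

Let $S$ and $\bar S$ be nondecreasing Lipschitz functions that vanish at $0$. We call them a \emph{clock with ratio $\rho\in(0,1]$} if there are nonoverlapping intervals $I_0,\bar I_0,I_1,\bar I_1,\dots$, in this order, such that $S$ rises by $\rho^k$ on $I_k$, $\bar S$ rises by $\rho^k$ on $\bar I_k$, and neither rises elsewhere. The interval $I_k$ is \emph{tick $k$}.

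\begin{lemma}\label{lem:clock}
There are a dual market, a run of it, and a clock $(S,\bar S)$ with rational ratio $\rho<1$ whose infinitely many ticks accumulate at the horizon. Moreover, there are six nodes with column sums at most $0.9$ such that every rational linear combination of $S$ and $\bar S$ is a nonnegative rational combination of their prices plus a rational multiple of $\theta$.
\end{lemma}

\begin{proof}
Let $\alpha=0.9$. For $i=1,2,3$, take two directed paths $b_{i,1},\dots,b_{i,10}$ and $h_{i,1},\dots,h_{i,10}$ of spot arcs of weight $1$. Add four spot arcs of weight $\alpha$:
\[
b_{1,10}\to b_{2,1},\qquad b_{2,10}\to b_{3,1},\qquad h_{2,10}\to h_{3,1},\qquad h_{3,10}\to h_{1,1}.
\]
\emph{Group $i$} consists of the ten on-demand arcs $b_{i,j}\to h_{i,11-j}$. Their margin is $1$ in group $2$ and $0$ in the other groups. The graph is acyclic. Let $\mu=(22,\,27.5,\,17.6)$. The nodes $b_{1,10},b_{2,10},b_{3,10}$ have drifts $\alpha\mu_2-\mu_1$, $\alpha\mu_3-\mu_2$ and $-\mu_3$, and all other drifts are zero.

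Give every arc of group $i$ the volume $\Xi_i/10$. By~\eqref{eq:price}, the first nodes of the six paths have the prices
\begin{align*}
y_{b_{1,1}}&=\Xi_1+\alpha\Xi_2+\alpha^2\Xi_3-\mu_1\theta,& y_{h_{2,1}}&=-\Xi_2-\alpha\Xi_3-\alpha^2\Xi_1,\\
y_{b_{2,1}}&=\Xi_2+\alpha\Xi_3-\mu_2\theta,& y_{h_{3,1}}&=-\Xi_3-\alpha\Xi_1,\\
y_{b_{3,1}}&=\Xi_3-\mu_3\theta,& y_{h_{1,1}}&=-\Xi_1.
\end{align*}
Group $i$ contributes $(11-j)\Xi_i/10$ to the price of $b_{i,j}$ and $-j\Xi_i/10$ to that of $h_{i,11-j}$. The difference does not depend on $j$. So all arcs of group $i$ have the same slack $\sigma_i$, and
\[
\sigma=\begin{pmatrix}0\\1\\0\end{pmatrix}+
\begin{pmatrix}1.1&\ 0.9\ &0.81\\0.81&1.1&1.8\\0.9&0&1.1\end{pmatrix}\Xi-\mu\theta .
\]
We let one group sell at a time:
\[
\begin{array}{lll}
\text{mode 1:}\quad&\Xi'=(20,0,0),\quad&\sigma'=(0,\,-11.3,\,0.4);\\
\text{mode 2:}&\Xi'=(0,25,0),&\sigma'=(0.5,\,0,\,-17.6);\\
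\text{mode 3:}&\Xi'=(0,0,16),&\sigma'=(-9.04,\,1.3,\,0).
\end{array}
\]
From $\sigma=(0,a,0)$, apply modes 1, 2 and 3 in turn, each until its decreasing slack reaches zero. The group that sells always has zero slack, so~\eqref{eq:slack} holds. The cycle ends at $(0,\rho a,0)$, where
\[
\rho=\frac{0.4\cdot0.5\cdot1.3}{11.3\cdot17.6\cdot9.04}<\frac12 .
\]
It lasts $\beta a$ for a rational $\beta<0.1$. Repeating it forever gives a Lipschitz run with horizon $\beta/(1-\rho)<1$. Suitable rational multiples of $\Xi_1$ and $\Xi_2$ form the clock.

For the last assertion, the three displayed prices on the left span all linear forms in $\Xi$, up to multiples of $\theta$. Also, the combination of all six prices with weight $1$ in the first row and weight $1-\alpha$ in the other rows is a multiple of $\theta$. Adding a large multiple of this combination makes all coefficients nonnegative.\qed
\end{proof}

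\subsection{Programming the Volumes}

For a Lipschitz function $f$ with $f(0)\le0$, define its \emph{peak} by
\[
\pk f(\theta)=\max\Bigl\{0,\ \max_{0\le\xi\le\theta}f(\xi)\Bigr\}.
\]
The peak starts at $0$, is at least $f$, and rises only where it equals $f$. Its Lipschitz constant is at most that of $f$. A \emph{peak system} is a system of equations
\begin{equation}\label{eq:peak}
X_i=\pk{f_i},\qquad f_i=-c_i+\sum_{j=1}^nA_{ij}X_j+p_i\qquad(i=1,\dots,n),
\end{equation}
with rational coefficients and constants $c_i\ge0$. Each $p_i$ is a linear combination of $\theta$ and the functions $S,\bar S$ of Lemma~\ref{lem:clock}. The horizon $H$ is that of Lemma~\ref{lem:clock} if $S$ or $\bar S$ appears, and is $1$ otherwise. We call $X_1$ the \emph{output}.

The system is \emph{weakly coupled} if its variables are divided into ordered layers so that $A_{ij}=0$ when $j$ is in a later layer than $i$, and $|A_{ij}|\le\frac1{200n}$ when they are in the same layer. The coefficients may have either sign.

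\begin{lemma}\label{lem:program}
Given a weakly coupled peak system, one can compute in polynomial time an acyclic instance, a deadline $T$, an arc $e^*$ and a rational $\zeta>0$ with the following properties. The constants $c_i$ affect only the transit times. For every Lipschitz solution $X$: if $X_1(H)=0$, the makespan is $T$ and $e^*$ is unused; otherwise, the makespan is at most $T-\zeta X_1(H)$ and $e^*$ is used.
\end{lemma}

\begin{proof}
Peaks commute with positive scaling. Multiplying the variables of layer $k$ by $\delta^k$, for a small rational $\delta$, we may assume that $|A_{ij}|\le\frac1{200n}$ for all $i,j$. Multiplying all variables by a further small factor, we may make the coefficients of the $p_i$ as small as we need.

Let $\eta=\frac1{20n}$. Let $J$ be the all-ones $n\times n$ matrix and $E$ its strictly lower triangular part. Put
\[
P=I-\eta E,\qquad R=(2-\eta)(I-A),\qquad B=P+P^\top-P^\top RP .
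\]
Expanding gives
\[
B=\eta J-\eta^2(E+E^\top)-(2-\eta)\eta^2E^\top E+(2-\eta)P^\top AP .
\]
The entries of the last three terms are at most $\eta/20$, $\eta/10$ and $\eta/4$ in absolute value. So every entry of $B$ lies in $[\eta/2,\,3\eta/2]$.

Build a market with nodes $b_i,h_i$ for $i=1,\dots,n$. It has on-demand arcs $b_i\to h_i$, with margin $(2-\eta)c_i$ and volume $X_i$. It has spot arcs $b_i\to b_j$ and $h_j\to h_i$ of weight $\eta$ for $i<j$, and $b_i\to h_j$ of weight $B_{ij}$ for all $i,j$. All row and column sums are at most $\frac18$.

Let $w=-(2-\eta)P^\top p$. If the clock appears, add a disjoint copy of the market of Lemma~\ref{lem:clock}. By that lemma, we can add $w_i$ to the price equation of $b_i$, using a drift at $b_i$ and spot arcs from $b_i$ to the six clock nodes. If the clock does not appear, the drift suffices. Since the coefficients of $p$ are small, the affected row and column sums stay below $1$. The run of the clock is unaffected.

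In vector form, \eqref{eq:price} now reads $Py_h=-X$ and $P^\top y_b=By_h+X+w$. Hence
\[
y_b-y_h=P^{-\top}(P+P^\top-B)P^{-1}X+P^{-\top}w=RX-(2-\eta)p .
\]
The slack of $b_i\to h_i$ is therefore $(2-\eta)(X_i-f_i)$, and~\eqref{eq:peak} implies~\eqref{eq:slack}.

Finally, add an exposed node $r$ with one spot arc $r\to h_1$ of weight $\frac12$. The first row of $E$ is zero, so $y_r=y_{h_1}/2=-X_1/2$, which is nonincreasing. The market is acyclic, with the order $r,b_1,\dots,b_n,h_n,\dots,h_1$ followed by the clock.

Let $K_0$ bound the Lipschitz constants of the $p_i$. By~\eqref{eq:peak}, the largest Lipschitz constant $K_1$ of the $X_i$ satisfies $K_1\le K_0+K_1/200$. Together with~\eqref{eq:price}, this gives a computable Lipschitz bound $K$ for the run, independent of the $c_i$. All numbers used have polynomial bit length, and Lemma~\ref{lem:realize} completes the proof.\qed
\end{proof}

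Both of our reductions divide a tick into shorter parts.

\begin{lemma}\label{lem:divide}
Let $(S,\bar S)$ be any clock with ratio $\rho$. Cut each tick into $p$ consecutive parts on which $S$ rises equally, and put
\[
Z_j=\pk{S-\tfrac jp\rho\bar S-\tfrac jp}\quad(0\le j\le p),\qquad U_j=p\,(Z_{j-1}-Z_j)\quad(1\le j\le p).
\]
Then $U_j$ rises monotonically by $\rho^k$ on part $j$ of tick $k$, and is constant elsewhere.
\end{lemma}

\begin{proof}
We claim that at the start of $I_k$ the argument of $Z_j$ lies $\frac jp\rho^k$ below $Z_j$. This holds for $k=0$. Given the claim for $k$, the argument catches up with $Z_j$ at the end of part $j$, and $Z_j$ rises with $S$ for the rest of the tick. On $\bar I_k$ the argument falls by $\frac jp\rho^{k+1}$, which gives the claim for $k+1$. So $Z_j$ rises with $S$ exactly on parts $j+1,\dots,p$.\qed
\end{proof}

\section{Computational Consequences}

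We now apply these lemmas, first to approximate prediction and then to exact prediction. We give the ideas here and complete proofs in the Appendix.

\subsection{Approximate Prediction}

\begin{lemma}\label{lem:computable}
There is an algorithm that, given an instance and a rational $\delta>0$, computes the makespan with additive error at most $\delta$.
\end{lemma}

The algorithm searches through finer and finer approximate equilibria. Compactness and the uniqueness theorem of~\cite{OSV21} show that it stops. Our next result limits how fast any such algorithm can be.

\begin{theorem}\label{thm:pspace}
Given an instance and $k$ in unary, it is PSPACE-hard to compute the makespan with additive error $2^{-k}$. It is also PSPACE-hard to decide whether a given arc is used. Both statements hold for acyclic instances whose equilibrium has finitely many phases.
\end{theorem}

\begin{proof}[sketch]
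Dividing ticks recursively produces a traversal of a binary tree of depth $m$, using $O(m)$ variables. A running maximum computes the OR of the children of a node, and subtraction computes its negation. A peak system without feedback can therefore evaluate a quantified Boolean formula.
\end{proof}

\subsection{Exact Prediction}

For a vector $z$, write $z^+$ for its coordinatewise positive part.

\begin{lemma}\label{lem:machine}
There is an integer matrix $Q$ such that the halting problem reduces to the following question. Given a nonzero, nonnegative integer vector $z_0$ with first coordinate $0$, does some term of the sequence $z_{k+1}=(Qz_k)^+$ have a positive first coordinate?
\end{lemma}

\begin{proof}
A two-counter machine has instructions of two kinds. An increment adds one to a counter and jumps. A test jumps to one state if a counter is zero, and otherwise decrements it and jumps to another. By Minsky's theorem~\cite{M67}, there is a fixed such machine whose halting from given initial counter values is equivalent to the halting problem. Let its halting state jump to itself and differ from its initial state.

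Encode a configuration by the indicators $s_i$ of the states, with the halting state first, and by the two counter values. For each test $i$, on a counter with value $c$, also record $o_i=(s_i-c)^+$. Then $o_i$ indicates that the zero branch is taken, and $s_i-o_i$ that the other branch is taken. So the next indicators and counter values are integer linear functions of the encoding, and they equal their own positive parts. Each next $o_i$ is the positive part of a difference of two of these functions.\qed
\end{proof}

\begin{theorem}\label{thm:main}
Deciding whether the equilibrium makespan is less than a given deadline is equivalent to the halting problem. Deciding whether a given arc is used is undecidable. Both statements hold for a fixed acyclic graph with fixed capacities, inflow rate, mass, deadline and arc, when only the transit times are given as input.
\end{theorem}

\begin{proof}[sketch]
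We store a small number as the difference of two peaks. One is the peak of a large waveform derived from the clock. The other is the peak of the same waveform plus a small input. While the waveform is well below its record, the stored number does not change. When the waveform sets a clear new record, the number is replaced by the input. When the waveform exactly ties its record, the number becomes the maximum of its old value and the input.

Three banks of such registers carry out $z\mapsto\gamma^3(Qz)^+$ once per tick. The factor $\gamma$ does not affect signs, so we can take it small enough for Lemma~\ref{lem:program} to apply. The output is the peak of the register that represents the halting state.
\end{proof}

\appendix
\section{Appendix: Proofs}

\subsection{Proof of Lemma~\ref{lem:computable}}

\begin{proof}
In an equilibrium the arcs with nonnegative gap form an acyclic graph, because no cycle has zero transit time. So $x_e'\le1$. By (E2) and (E3), almost everywhere each $\ell_w'$ with $w\ne s$ equals $x_e'/\nu_e$ or $\ell_v'$ for some arc $e=vw$ of this graph. Hence all the functions are $L$-Lipschitz, where $L=\max\{1,1/u,\max_e1/\nu_e\}$.

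Let $\mathcal K$ be the set of all families $(\ell,x)$ of nondecreasing $L$-Lipschitz functions on $[0,M]$ with the prescribed $\ell_s$ and initial values. It is compact in the uniform norm. For rational $a<b$ in $[0,M]$, write $\Delta f=f(b)-f(a)$. By continuity, a member of $\mathcal K$ is an equilibrium if and only if (E1) and (E2) hold at all rational points and, for all such $a,b$ and all arcs $e=vw$,
\begin{gather*}
\Delta x_e-\nu_e\Delta\ell_w\le0,\qquad
\min\Bigl\{\min_{[a,b]}q_e,\ \nu_e\Delta\ell_w-\Delta x_e\Bigr\}\le0,\\
\min\Bigl\{-\max_{[a,b]}q_e,\ \Delta x_e\Bigr\}\le0 .
\end{gather*}
After scaling, these conditions form a computable list of inequalities $F_i\le0$. Each $F_i$ is $1$-Lipschitz on $\mathcal K$ and can be evaluated exactly on rational piecewise linear families.

At stage $j$, list a finite $2^{-j}$-net of $\mathcal K$ made of such families. Keep those with $F_i\le2^{-j}$ for all $i\le j$. Some kept family is within $2^{-j}$ of an equilibrium. Stop if $2^{-j}\le\delta/2$ and the kept values of $\ell_t(M)$ differ by at most $\delta/2$, and output any of them. The error is at most $\delta$.

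If the algorithm never stopped, compactness would give two limits of kept families whose values of $\ell_t(M)$ differ by at least $\delta/2$. Both would be equilibria, contradicting uniqueness of the labels.\qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pspace}}

\begin{proof}
It is PSPACE-complete to decide $\forall a_1\exists a_2\cdots\forall a_{m-1}\exists a_m\,\psi(a)$, where $\psi$ is in conjunctive normal form~\cite{SM73}. For $a\in\{0,1\}^m$ let $V(a)=\psi(a)$. For shorter strings let $V(a)=\neg(V(a0)\vee V(a1))$. The formula is true exactly when $V(\emptyset)=1$. We build a peak system on $[0,1]$, in which each variable depends only on earlier ones, whose output ends at $V(\emptyset)$.

\textit{Traversing the tree.}
We define clocks $(S_i,\bar S_i)$ with ratio $1$, for $i=0,\dots,m$. Clock $i$ has adjacent intervals $I_a,\bar I_a$ for each $a\in\{0,1\}^i$. Start with $\bar S_0=\pk{2\theta-1}$ and $S_0=2\theta-\bar S_0$. Apply Lemma~\ref{lem:divide} to clock $i$ with six parts, obtaining $U_{i,1},\dots,U_{i,6}$, and put
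\[
S_{i+1}=U_{i,1}+U_{i,3},\qquad \bar S_{i+1}=U_{i,2}+U_{i,4},\qquad C_i=U_{i,5}-U_{i,6}.
\]
Thus, for $i<m$, the first four parts of $I_a$ are $I_{a0},\bar I_{a0},I_{a1},\bar I_{a1}$. The function $C_i$ is a pulse of height $1$ on the last two parts of each tick, and is zero elsewhere.

Let $D=U_{m,1}-U_{m,2}$, a pulse on the first two parts of each leaf's tick. For each $j=1,\dots,m$, repeat the construction from depth $j$ onward, starting from the clock $(U_{j-1,3},U_{j-1,4})$. This visits only strings with $a_j=1$. It yields a function $D_j$ that equals $D$ on those leaves and is zero elsewhere.

\textit{Remembering a pulse.}
Suppose that $f$ vanishes outside the interiors of the ticks of clock $i$, and that its maximum on each tick is $0$ or $1$. Define
\[
\Lambda_i f=\pk{f+\bar S_i}-\bar S_i\ \ge0 .
\]
If $\Lambda_if$ is zero at the start of $I_a$, then on $I_a$ it equals the running maximum of $f$ since that start. On $\bar I_a$ the function $\bar S_i$ rises by $1$ while $f=0$, so $\Lambda_if$ returns to zero. It stays zero until the next tick. By induction, this description holds for every tick.

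\textit{Evaluating the formula.}
For each clause $\kappa$, let $f_\kappa$ be $D$ minus one term for each literal: $D_j$ for the literal $a_j$, and $D-D_j$ for $\neg a_j$. On the tick of leaf $a$, the maximum of $f_\kappa$ is $1$ if $a$ falsifies $\kappa$, and $0$ otherwise. Put
\[
F_m=C_m-\sum_\kappa\Lambda_mf_\kappa,\qquad F_i=C_i-\Lambda_iF_{i+1}\quad(i<m).
\]
We claim that $F_i$ has maximum $V(a)$ on $I_a\cup\bar I_a$ for each $a\in\{0,1\}^i$, and vanishes outside the interiors of these intervals.

In every case $F_i\le0$ outside the pulses of $C_i$. During the pulse of a leaf $a$, the subtracted term is the number of falsified clauses. This proves the claim for $i=m$. For $i<m$, the claim for $i+1$ shows that the description of $\Lambda_i$ applies to $F_{i+1}$. During the pulse of $a$, the subtracted term is then $\max\{V(a0),V(a1)\}$. This proves the claim for $i$. So the output $\pk{F_0}$ ends at $V(\emptyset)$.

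The system has $O(m^2)$ variables plus one for each clause. It is weakly coupled, with one variable in each layer. By Lemma~\ref{lem:program}, the arc $e^*$ is used exactly when the formula is true. The makespan is at most $T-\zeta$ in that case and is $T$ otherwise, and $\zeta$ has polynomial bit length. Finally, a peak of a function with finitely many linear pieces has finitely many linear pieces, so the equilibrium has finitely many phases.\qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $Q$ and $z_0$ from Lemma~\ref{lem:machine}, and let $\omega\ge1$ bound the absolute row sums of $Q$. Take the clock of Lemma~\ref{lem:clock}, with ratio $\rho$. Use Lemma~\ref{lem:divide} to cut each tick into $13$ parts, with functions $U_1,\dots,U_{13}$. For $j=1,\dots,6$, \emph{step $j$} of a tick consists of parts $2j-1$ and $2j$.

There are three banks of registers. Each bank has one register for each coordinate of $z_0$. In each step one bank is active and performs one operation:
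\[
\begin{array}{l|cccccc}
\text{step}&1&2&3&4&5&6\\ \hline
\text{active bank}&3&2&1&3&2&1\\
\text{operation}&\ \text{load}\ &\ \text{load}\ &\ \text{load}\ &\ \text{load}\ &\ \text{load}\ &\ \text{raise}
\end{array}
\]
For each bank, summing over the steps in which it is active, define
\[
\Gamma=-1+\sum_{\text{load steps }j}(2U_{2j-1}-U_{2j})+\sum_{\text{raise steps }j}(U_{2j-1}-U_{2j})+(1-\rho)U_{13},
\]
and let $O=\pk\Gamma$. In tick $k$, write $\Delta=\rho^k$. By induction, $O-\Gamma=\Delta$ at the start and end of every step of the tick. In a load step $\Gamma$ exceeds its previous record by $\Delta$, and in a raise step it exactly ties that record. In part $13$ the difference $O-\Gamma$ falls to $\rho\Delta$, and it stays there until the next tick.

Each register has a variable $X$, an initial value $Y_0$, a \emph{content} $Y$ and an \emph{input} $W$. With $\Gamma$ and $O$ taken from its bank, they are related by
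\begin{equation}\label{eq:register}
X=\pk{\Gamma+W-Y_0},\qquad Y=X-O+Y_0 .
\end{equation}
Writing $Y^i$ and $W^i$ for the vectors of bank $i$, we set
\[
W^1=\gamma QY^3,\qquad W^2=\gamma Y^1,\qquad W^3=\gamma Y^2 .
\]
The initial values are $\kappa z_0$ in bank $1$, where $\kappa=\rho/(2\|z_0\|_\infty)$, and zero in the other banks. The output is the peak of the first coordinate of $Y^1$.

Let $n$ be the total number of variables, and choose a rational $\gamma>0$ with $\gamma\omega\le\min\{\rho,\frac1{200n}\}$. The argument of every peak is nonpositive at $\theta=0$, so we have a peak system. It is weakly coupled, with four layers: the variables of Lemma~\ref{lem:divide}, the three variables $O$, the registers, and the output. Only the constants of the system depend on $z_0$.

\begin{claim}
The system has a Lipschitz solution in which $Y^1=\kappa\gamma^{3k}z_k$ and $Y^2=0$ at the start of tick $k$, for every $k$.
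\end{claim}

\begin{proof}
We construct the solution one step at a time. Consider a step of tick $k$, and suppose that all contents are at most $\rho\Delta/2$ in absolute value when it starts. Since $\gamma\omega\le1$, the inputs obey the same bound. Keep the variables of the two inactive banks constant during the step. Their contents are then constant, and so is the input of the active bank.

Take an active register, with input $W$ and content $Y$ at the start of the step. Let $G$ be the running maximum of $\Gamma$ within the step, minus the value of $O$ at the start of the step. Equation~\eqref{eq:register} holds for this register exactly when its content is
\begin{equation}\label{eq:update}
\max\{Y,\ G+W\}-\max\{0,G\}.
\end{equation}
This value always lies between $Y$ and $W$, so the bound $\rho\Delta/2$ holds throughout the step. In a load step $G$ rises from $-\Delta$ to $\Delta$, and the final content is $W$. In a raise step $G$ rises from $-\Delta$ to $0$, and the final content is $\max\{Y,W\}$.

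Now take an inactive register. Throughout the step, $O-\Gamma\ge\rho\Delta\ge W-Y$. This says that $\Gamma+W-Y_0\le X$, so keeping $X$ constant does satisfy~\eqref{eq:register}. The same argument applies to all registers from the start of part $13$ until the next tick.

Suppose that tick $k$ starts with $Y^1=w$ and $Y^2=0$, where $w=\kappa\gamma^{3k}z_k$. The six steps produce, in order,
\[
Y^3=0,\quad Y^2=\gamma w,\quad Y^1=0,\quad Y^3=\gamma^2w,\quad Y^2=0,\quad Y^1=(\gamma^3Qw)^+ .
\]
The last vector is $\kappa\gamma^{3(k+1)}z_{k+1}$, as required. All contents at the end of the tick are at most $\gamma\omega\|w\|_\infty\le\rho^{k+2}/2$ in absolute value, which is the bound needed in tick $k+1$. The bound holds in tick $0$ by the choice of $\kappa$.

On each step, every register variable is constant, or is the maximum of a constant and a shifted running maximum of $\Gamma$. So these variables are Lipschitz, with the same bound as the three functions $\Gamma$. The solution extends to the horizon $H$ by continuity.\qed
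\end{proof}

\begin{claim}
In this solution, the output is positive at $H$ if and only if some $z_k$ has a positive first coordinate.
\end{claim}

\begin{proof}
One direction is immediate from the first claim. For the other, suppose that every $z_k$ has first coordinate zero, and consider the first register of bank $1$. In step $3$ its starting content and its input are both zero. In step $6$ its starting content is zero, its input is nonpositive, and $G\le0$. In both steps~\eqref{eq:update} is identically zero. The content is constant at all other times, so the output is zero.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:program} to this system. By the two claims, the makespan is less than $T$ if and only if $e^*$ is used, and this happens if and only if some $z_k$ has a positive first coordinate. Only the transit times depend on $z_0$. By Lemma~\ref{lem:machine}, the halting problem reduces to both questions.

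Conversely, given any instance and deadline $T$, run the algorithm of Lemma~\ref{lem:computable} with $\delta=1,\frac12,\frac14,\dots$, and stop once the estimate is below $T-\delta$. This procedure halts if and only if the makespan is less than $T$.\qed
\end{proof}

\end{document}
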